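\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Poisson Brackets of Partitions of Unity and Volume}
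\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
L.~Polterovich conjectured a lower bound for the Poisson bracket invariant of an open cover which depends on the size of the covering sets and not on the way they overlap. We prove this conjecture for covers by symplectic balls on all closed symplectically aspherical manifolds, and more generally on all essential ones. The constant depends neither on the manifold nor on its dimension. The result is a case of a general lower bound in terms of volume. Conversely, above dimension two, the infimum of the invariant over covers by copies of a domain depends only on the volume of the domain and on the image of its fundamental group. In particular, the topological assumption cannot be dropped.
\end{abstract}

\section{Introduction and results.}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. For a finite smooth partition of unity $\cF=\{f_i\}_{i\in I}$ on $M$, put
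\[
\nu(\cF):=\max_{x,y\in[-1,1]^{I}}\Big\|\Big\{\sum_{i}x_if_i,\sum_{j}y_jf_j\Big\}\Big\|,
\]
where $\|\cdot\|$ is the uniform norm. The {\it Poisson bracket invariant} $pb(\cU)$ of a finite open cover $\cU=\{U_i\}_{i\in I}$ is the infimum of $\nu(\cF)$ over the partitions of unity with $\supp f_i\subset U_i$. Polterovich \cite{P1,P2} showed that it bounds from below the noise of a quantum measurement that locates a particle in one of the sets $U_i$. He proposed the following uncertainty principle, in which $e(\cU)$ is the largest displacement energy of a set of the cover.

\begin{conj}\label{con:pb}
There is $C=C(M,\omega)>0$ such that $pb(\cU)\geq C/e(\cU)$ for every finite cover $\cU$ of $M$ by displaceable open sets.
\end{conj}

Buhovsky, Logunov and Tanny \cite{BLT} proved the conjecture for surfaces, and Payette \cite{Pay} gave a proof for surfaces of positive genus. In higher dimensions, the lower bounds have come from Floer theory, starting with the work of Entov, Polterovich and Zapolsky \cite{EPZ}. Covers by symplectic balls have been the main test case: see Polterovich \cite{P2}, Seyfaddini \cite{Sey}, Ishikawa \cite{Ish}, Tanny \cite{Tan}, Buhovsky--Tanny \cite{BT} and Lalonde--Payette \cite{LP}. For balls of capacity $a$, the best of these bounds are of order $1/(d^2a)$, where $d$ counts the neighbours of a set in the cover. They give nothing as the overlaps grow. In this paper we remove the dependence on the overlaps, by a method that uses no Floer theory.

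We measure the size of open sets and of covers by
\[
v(U):=\Big(\int_U\omega^n\Big)^{1/n},\qquad v(\cU):=\max_{i\in I}v(U_i).
\]

\begin{rem}\label{rem:balls}
A {\it symplectic ball} $U\subset M$ is the image of a round open ball in $\R^{2n}$ under an arbitrary symplectic embedding. If the radius is $r$, then $v(U)$ equals the capacity $\pi r^2$. The energy--capacity inequality of Lalonde and McDuff \cite{LM} states that $e(U)\geq\pi r^2/2$.
\end{rem}

With a partition of unity $\cF$ on a manifold of dimension $m$ we associate the density
\[
J_\cF:=\sum_{i_1,\dots,i_m\in I}|df_{i_1}\wedge\dots\wedge df_{i_m}|.
\]
The symplectic form enters our volume bound only through the next lemma, which is proved in Appendix~\ref{app:linear}.

\begin{lemma}\label{lem:linear}
On $(M^{2n},\omega)$ we have the pointwise inequality $J_\cF\leq\frac12\,(\pi\,\nu(\cF))^n\,|\omega^n|$.
\end{lemma}

\subsection{Lower bounds in all dimensions.}

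Following Gromov \cite{Gr}, we call $M$ {\it essential} if its fundamental class has non-zero image in $H_{2n}(B\pi_1(M);\Z)$. If $\omega$ vanishes on $\pi_2(M)$, then $[\omega]$ is pulled back from $B\pi_1(M)$, so $M$ is essential. The blow-ups of such a manifold at points are essential as well. Here is our main result.

\begin{thm}\label{thm:balls}
Let $(M,\omega)$ be an essential closed symplectic manifold of any dimension, and let $\cU$ be a finite cover of $M$ by symplectic balls of capacity at most $a$. Then
\[
pb(\cU)\geq\frac{1}{24\pi\,a}\qquad\text{and}\qquad pb(\cU)\geq\frac1{48\pi\,e(\cU)}.
\]
\end{thm}

We deduce it from a statement about sets of any shape in any closed symplectic manifold.

\begin{defin}
The {\it degree} of a cover is the largest number of its sets that have a common point. A finite open cover of a closed $m$-manifold is {\it full} if every finite open cover that refines it has degree at least $m+1$. An open set is {\it $\pi_1$-trivial} if all its loops are contractible in $M$.
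\end{defin}

\begin{thm}\label{thm:volume}
Every full cover $\cU$ of a closed symplectic manifold satisfies
\[
pb(\cU)\geq\frac1{24\pi\,v(\cU)}.
\]
\end{thm}

\begin{prop}\label{pro:full}
A finite open cover $\cU$ of $M$ is full in each of the following cases:
\begin{enumerate}
\item[(1)] $M$ is essential and the sets of $\cU$ are $\pi_1$-trivial;
\item[(2)] $\cU$ refines a finite good cover, that is, an open cover all of whose non-empty intersections are contractible;
\item[(3)] the sets of $\cU$ have diameter less than $\delta$, where $\delta>0$ depends only on $M$ and a Riemannian metric on it.
\end{enumerate}
\end{prop}

By case (3), the conclusion of Theorem~\ref{thm:balls} holds on {\it every} closed symplectic manifold for balls of diameter less than $\delta$, however distorted they are and however small their capacity. This case also strengthens the bound $pb(\cU)\geq c(n)/\epsilon^2$ for sets of diameter at most $\epsilon$, which was derived in \cite{BLT} from $C^0$-rigidity.

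Behind Theorem~\ref{thm:volume} lies an inequality that involves no geometric structure at all.

\begin{thm}\label{thm:jacobian}
Let $\cU=\{U_i\}_{i\in I}$ be a full cover of a closed smooth $m$-manifold, and let $\cF$ be a partition of unity subordinate to it. Then
\[
\max_{i\in I}\int_{U_i}J_\cF\geq\frac1{6m\,2^m}.
\]
\end{thm}

This is a relative of Guth's theorem that a Riemannian manifold whose unit balls have small volume has small Urysohn width \cite{Gu}; see also Papasoglu \cite{Pap}. The proof is different from theirs. It combines two ideas of \cite{BLT}, counting intersections of level sets and ordering sets at random, with the Lov\'asz local lemma. The local lemma has been used before to bound dimension under volume doubling assumptions, for instance in \cite{YZ}. No such assumption is available here.

\subsection{Only volume and fundamental group matter.}

It may seem that passing to volume discards most of the symplectic information. Our second group of results shows that, above dimension two, this information has no effect. For a non-empty connected open set $U\subset M$, let $pb_M(U)$ be the infimum of $pb(\cU)$ over all finite covers of $M$ by images of $U$ under Hamiltonian diffeomorphisms.

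\begin{thm}\label{thm:shape}
Let $\dim M\geq4$, and let $U,V\subset M$ be non-empty connected open sets. Suppose that $v(V)\leq v(U)$ and that the image of $\pi_1(V)$ in $\pi_1(M)$ is conjugate to a subgroup of the image of $\pi_1(U)$. Then $pb_M(U)\leq pb_M(V)$.
\end{thm}

Thus $pb_M(U)$ is determined by the volume of $U$ and the image of its fundamental group. In two opposite situations we find its order of magnitude.

\begin{thm}\label{thm:order}
Let $\dim M\geq4$, and let $U\subset M$ be a non-empty connected open set.
\begin{enumerate}
\item[(1)] We always have $pb_M(U)\leq C/v(U)$, where $C=C(M,\omega)$.
\item[(2)] If $M$ is essential and $U$ is $\pi_1$-trivial, then $pb_M(U)\geq1/(24\pi\,v(U))$.
\item[(3)] If $M$ is simply connected, then $pb_M(U)=0$.
\end{enumerate}
\end{thm}

\begin{rem}\
\begin{itemize}
\item Lalonde and Payette \cite{LP} studied the infimum of $pb$ over covers by balls of capacity $a$, as a function of $a$. For $\dim M\geq4$, this function is comparable to $1/a$ if $M$ is essential and vanishes if $M$ is simply connected. In particular, on $\mathbb{CP}^n$ with $n\geq2$, the Floer-theoretic bounds for balls have to deteriorate as the overlaps grow.
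\item Neither hypothesis of Theorem~\ref{thm:balls} can simply be dropped from the bound by $e(\cU)$, and so Conjecture~\ref{con:pb} needs restrictions of this kind. For the hypothesis on $M$, this is (3). For the hypothesis on the sets, apply (1) to a polydisc with one factor of area $a\to0$ and the others fixed. Its displacement energy is $O(a)$, while $v$ is of order $a^{1/n}$.
\item We do not know whether an inessential manifold of dimension at least four with non-trivial fundamental group can satisfy the conjecture for balls.
\end{itemize}
\end{rem}

The upper bounds rest on an approximation theorem. Fix a Riemannian metric on $M$.

\begin{thm}\label{thm:approx}
Let $\dim M=2n\geq4$, and let $\psi$ be a diffeomorphism of $M$ that preserves $\omega^n$ and is isotopic to the identity. For every $\epsilon>0$ there are a Hamiltonian diffeomorphism $\phi$ and finitely many metric balls, of radii $r_j$ with $\sum_jr_j^{2n-1}<\epsilon$, such that $\dist(\phi(z),\psi(z))<\epsilon$ for all $z$ outside these balls.
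\end{thm}

With an exceptional set of small volume, this follows from Katok's lemma \cite{Ka}. With an empty exceptional set it is false, by the Eliashberg--Gromov theorem. What we need is an exceptional set of small perimeter. The question of how much must be removed from a domain in order to squeeze it was studied by Sackel, Song, Varolgunes and Zhu \cite{SSVZ}. Opshtein and Schlenk \cite{OS} showed that a four-dimensional ball can be squeezed arbitrarily once finitely many Lagrangian discs are removed.

Sections~\ref{sec:lll} and~\ref{sec:full} contain the proofs of the lower bounds. Theorem~\ref{thm:approx} is proved in Section~\ref{sec:approx}, and Theorems~\ref{thm:shape} and~\ref{thm:order} in Section~\ref{sec:copies}.

\section{Level sets and the local lemma.}\label{sec:lll}

We use the following form of the Lov\'asz local lemma, see \cite{ES} and \cite[Section 5.1]{AS}. Here $\mathrm e=2.718\ldots$

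\begin{lemma}\label{lem:lll}
Let $\{E_\varphi\}$ be events indexed by the vertices of a finite graph in which every vertex has at most $d$ neighbours. Suppose that
\[
\Prob\Big(E_\varphi\cap\bigcap_{\varphi'\in\Sigma}E_{\varphi'}^c\Big)\leq p\cdot\Prob\Big(\bigcap_{\varphi'\in\Sigma}E_{\varphi'}^c\Big)
\]
whenever the set $\Sigma$ contains neither $\varphi$ nor any of its neighbours. If $\mathrm e\,p\,(d+1)\leq1$, then with positive probability none of the events occurs.
\end{lemma}

The idea of the proof of Theorem~\ref{thm:jacobian} is as follows. Cut every $f_i$ at $L$ equally spaced levels, so that each point lies in about $L$ of the superlevel sets. If these sets are stacked in a random order, their visible parts divide $M$ into cells. Do this $m$ times independently. If the $m$ systems of walls have no common point, the open cells form a refinement of degree at most $m$. The expected number of common points in a region is roughly the integral of $J_\cF$ over it. If the theorem fails, this number is small in every $U_i$, though perhaps not in $M$, and the local lemma is made for such a situation.

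There is one obstacle. The sets that contain a given point may have very large boundaries, and then too many events depend on each other. We overcome it by stacking the pairwise {\it intersections} of the superlevel sets.

\begin{proof}[Proof of Theorem~\ref{thm:jacobian}]
Suppose that for some $\eta<1/(6m2^m)$ we have $\int_{U_i}J_\cF<\eta$ for all $i$. We will construct a refinement of $\cU$ of degree at most $m$. Put $N:=|I|$.

\medskip\noindent\underline{Step 1: layers.}
Let $L>N$ be an integer and let $\theta\in(0,1)^m$. A {\it layer of colour} $k\in\{1,\dots,m\}$ is a triple $a=(k,i,l)$ with $i\in I$ and $l\in\{0,\dots,L-1\}$. It determines an open and a closed set,
\[
S_a:=\Big\{f_i>\frac{l+\theta_k}{L}\Big\}\ \subset\ S_a^+:=\Big\{f_i\geq\frac{l+\theta_k}{L}\Big\}\ \subset\ U_i.
\]
For given $k$ and $i$, a point $z$ lies in at least $Lf_i(z)-1$ of the sets $S_a$ and in at most $Lf_i(z)+1$ of the sets $S_a^+$. Hence, among the layers of one colour,
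\begin{equation}\label{eq:layers}
\#\{a:z\in S_a\}\geq L-N,\qquad\#\{a:z\in S_a^+\}\leq L+N.
\end{equation}

A {\it crossing} is a tuple $(z;a_1,\dots,a_m)$, where $a_k$ has colour $k$ and $z\in S_{a_k}^+\setminus S_{a_k}$ for every $k$. We claim that for all large $L$ one can choose $\theta$ so that
\begin{equation}\label{eq:crossings}
\#\{\text{crossings with }z\in U_i\}\leq\eta L^m\qquad\text{for all }i\in I.
\end{equation}
For $t\in[0,1]^m$ put
\[
K_i(t):=\sum_{i_1,\dots,i_m}\#\{z\in U_i:\ f_{i_1}(z)=t_1,\dots,f_{i_m}(z)=t_m\}.
\]
By the area formula, $\int K_i\,dt=\int_{U_i}J_\cF<\eta$. The left-hand side of (\ref{eq:crossings}) equals $L^mR_LK_i(\theta)$, where
\[
R_LK(\theta):=L^{-m}\sum_{l\in\{0,\dots,L-1\}^m}K\Big(\frac{l+\theta}L\Big).
\]
The operators $R_L$ have norm one on $L^1([0,1]^m)$, and $R_LK\to\int K$ uniformly if $K$ is continuous. Therefore $R_LK\to\int K$ in $L^1$ for every integrable $K$. Since $I$ is finite, the claim follows.

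\medskip\noindent\underline{Step 2: random tilings.}
A {\it tile of colour} $k$ is an ordered pair $t=(a,b)$ of layers of colour $k$. Put $T_t:=S_a\cap S_b$ and $T_t^+:=S_a^+\cap S_b^+$. Let $\cT_k(z)$ be the set of tiles $t$ of colour $k$ with $z\in T_t$. By (\ref{eq:layers}), it has at least $(L-N)^2$ elements.

Attach to all tiles independent exponential random variables $\xi_t$ of mean one. Almost surely they are distinct. Define
\[
V_t:=T_t\setminus\bigcup\{T_s^+:\ s\text{ has the same colour as }t\text{ and }\xi_s<\xi_t\}.
\]
These sets are open, each lies in a set of $\cU$, and those of one colour are pairwise disjoint. It is therefore enough to show that they cover $M$ with positive probability.

A {\it flaw} is a tuple $\varphi=(z;t_1,\dots,t_m)$, where $t_k$ has colour $k$ and $z\in T_{t_k}^+\setminus T_{t_k}$ for every $k$. With it we associate the event
\[
E_\varphi:=\{\xi_{t_k}<\xi_t\ \text{ for all }k\text{ and all }t\in\cT_k(z)\}.
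\]
Since $t_k\notin\cT_k(z)$,
\[
\Prob(E_\varphi)=\prod_{k=1}^m\frac1{|\cT_k(z)|+1}\leq p:=(L-N)^{-2m}.
\]
Suppose that $z$ lies in none of the $V_t$. Among the tiles $t$ of colour $k$ with $z\in T_t^+$, let $t_k$ be the one with the least $\xi_t$. Then $z\notin T_{t_k}$, because $z\notin V_{t_k}$. So $\varphi=(z;t_1,\dots,t_m)$ is a flaw, and $E_\varphi$ occurs. It remains to avoid all the events $E_\varphi$.

\medskip\noindent\underline{Step 3: counting neighbours.}
Call two flaws $(z;t_1,\dots,t_m)$ and $(z';s_1,\dots,s_m)$ neighbours if $z'\in T_{t_k}$ or $z\in T_{s_k}$ for some $k$. Put
\[
D:=\eta L^m\cdot2^m(L+N)^m.
\]
Every flaw $(z';s_1,\dots,s_m)$ arises from a crossing $(z';a_1,\dots,a_m)$ by choosing, for each $j$, a layer $b_j$ of colour $j$ with $z'\in S_{b_j}^+$, and then setting $s_j=(a_j,b_j)$ or $s_j=(b_j,a_j)$. By (\ref{eq:layers}) and (\ref{eq:crossings}), at most $D$ flaws have $z'$ in a given set $U_i$. In particular, there are finitely many flaws.

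Now fix a flaw $(z;t_1,\dots,t_m)$ and a colour $k$. As $T_{t_k}$ lies in some $U_i$, at most $D$ flaws satisfy $z'\in T_{t_k}$.

To count the flaws with $z\in T_{s_k}$, we choose $b_k$ first. Since $z\in T_{s_k}\subset S_{b_k}$, there are at most $L+N$ choices. Once $b_k=(k,i,l)$ is chosen, we know that $z'\in S_{b_k}^+\subset U_i$, which leaves at most $\eta L^m$ choices for the crossing. The other layers $b_j$ and the orders of the pairs can be chosen in at most $2^m(L+N)^{m-1}$ ways. Again we get at most $D$ flaws.

Altogether, every flaw has at most $2mD$ neighbours.

\medskip\noindent\underline{Step 4: the correlation inequality.}
Fix a flaw $\varphi=(z;t_1,\dots,t_m)$ and let $r_k:=|\cT_k(z)|$. Define new random variables by
\[
\xi'_{t_k}:=\frac{\xi_{t_k}}{r_k+1},\qquad\xi'_t:=\xi_t+\xi'_{t_k}\quad\text{for }t\in\cT_k(z),
\]
and $\xi'_t:=\xi_t$ for all other tiles. The law of $\xi'$ is the law of $\xi$ conditioned on $E_\varphi$. This follows, one colour at a time, from the equality of densities
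\[
(r+1)\,\mathrm e^{-u}\prod_{j=1}^r\mathrm e^{-u_j}=(r+1)\,\mathrm e^{-(r+1)u}\prod_{j=1}^r\mathrm e^{-(u_j-u)}\qquad\text{on }\{0<u<\min_ju_j\}.
\]

Let $\varphi'=(z';s_1,\dots,s_m)$ be a flaw that is not a neighbour of $\varphi$. Then $s_k\notin\cT_k(z)$, so $\xi'_{s_k}\leq\xi_{s_k}$. Also $t_k\notin\cT_k(z')$, so $\xi'_t\geq\xi_t$ for all $t\in\cT_k(z')$. Thus, if $E_{\varphi'}$ holds for $\xi$, it holds for $\xi'$. For any set $\Sigma$ of such flaws we obtain
\[
\Prob\Big(\bigcap_{\varphi'\in\Sigma}E_{\varphi'}^c\ \Big|\ E_\varphi\Big)\leq\Prob\Big(\bigcap_{\varphi'\in\Sigma}E_{\varphi'}^c\Big).
\]
Multiplying by $\Prob(E_\varphi)\leq p$ gives the hypothesis of Lemma~\ref{lem:lll}. Finally,
\[
\mathrm e\,p\,(2mD+1)\ \underset{L\to\infty}{\longrightarrow}\ 2\mathrm e\,m\,2^m\eta<1.
\]
For large $L$, the lemma provides an outcome in which the sets $V_t$ cover $M$. This contradicts the fullness of $\cU$.
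\end{proof}

\section{Bounds for full covers.}\label{sec:full}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Let $\cF$ be subordinate to $\cU$. Theorem~\ref{thm:jacobian} with $m=2n$ and Lemma~\ref{lem:linear} give
\[
\frac1{12n\,4^n}\leq\max_i\int_{U_i}J_\cF\leq\frac12\big(\pi\,\nu(\cF)\,v(\cU)\big)^n.
\]
Hence $\big(4\pi\,\nu(\cF)\,v(\cU)\big)^n\geq1/(6n)\geq6^{-n}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:full}]
These are standard arguments with nerves. Put $m=2n$, and suppose that $\cV=\{V_j\}$ refines $\cU$ and has degree at most $m$.

(1) Passing to connected components and then to a finite subcover, we may assume that the $V_j$ are connected. They are $\pi_1$-trivial, so the preimage of $V_j$ in the universal cover $\tilde M$ is a disjoint union of copies of $V_j$, freely permuted by $G=\pi_1(M)$. Let $\tilde P$ be the nerve of the resulting cover of $\tilde M$. It has dimension less than $m$. The vertices of any simplex lie over distinct sets $V_j$, so $G$ acts freely on the simplices. A partition of unity subordinate to $\cV$ lifts to $\tilde M$ and defines an equivariant map $\tilde M\to\tilde P$. Consequently the classifying map $M\to BG$ factors, up to homotopy, through the cell complex $\tilde P/G$. Since $H_m(\tilde P/G)=0$, the manifold $M$ is not essential, a contradiction.

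(2) By the nerve theorem, the canonical map from $M$ to the nerve of the good cover is a homotopy equivalence. Up to homotopy it factors through the nerve of $\cV$, whose dimension is less than $m$. This contradicts $H_m(M)\neq0$.

(3) Take for $\delta$ a Lebesgue number of a finite good cover.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balls}]
Balls are simply connected, so $\cU$ is full. By Remark~\ref{rem:balls}, $v(\cU)\leq a$ and $v(\cU)\leq2e(\cU)$. Apply Theorem~\ref{thm:volume}.
\end{proof}

\section{Approximation by Hamiltonian diffeomorphisms.}\label{sec:approx}

From now on $n\geq2$. For a bounded subset $E$ of $M$ or of $\R^{2n}$, define its {\it content} $\cH(E)$ as the infimum of $\sum r_j^{2n-1}$ over the finite covers of $\bar E$ by open balls of radii $r_j$. Content is monotone and subadditive, and a diffeomorphism of $M$ changes it by a bounded factor. Every set has open neighbourhoods of almost the same content. The content of a compact set is at most a constant times its $(2n-1)$-dimensional Hausdorff measure.

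\subsection{A local model.}

Write points of $\R^{2n}$ as $(\zeta,w)$, where $\zeta=(x,y)$ and $w=(p,q,\dots)\in\R^{2n-2}$. The symplectic form is $dx\wedge dy+dp\wedge dq+\cdots$, and $\lambda$ denotes a primitive of it. Fix a smooth, bounded, non-decreasing function $b:\R\to\R$ that vanishes for $x\leq0$ and is positive for $x>0$. Let $\alpha_t$ be the flow of $b(x)\partial_x$ on the plane.

\begin{lemma}\label{lem:model}
Let $K\subset\R^{2n}$ be compact and let $T,\epsilon>0$. There are a set $E$ with $\cH(E)<\epsilon$ and a Hamiltonian isotopy $\phi_t$ of $\R^{2n}$, generated by a function that vanishes on $\{x\leq-\epsilon\}$, such that
\[
|\phi_t(\zeta,w)-(\alpha_t(\zeta),w)|<\epsilon\qquad\text{for all }(\zeta,w)\in K\setminus E,\ t\in[0,T].
\]
\end{lemma}

The flow $\alpha_t$ expands area, so it can be imitated by area preserving embeddings of a punctured plane, which inflate the punctures. A similar device appears in the work of Haim-Kislev, Hind and Ostrover \cite{HHO}. These embeddings change the actions of loops, and the main task is to restore them. For this we use the variables $p,q$, through a lift of the kind familiar from symplectic folding \cite{LM}.

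\begin{proof}
Choose $R$ so that $|\zeta|,|w|<R$ on $K$. We use small positive parameters $s,\eta,h,\delta$, which are chosen in this order and satisfy $s<\epsilon$, $\eta<s/20$, $h<\eta$ and $\delta<\eta/4$. The letter $Q$ runs over the squares of side $s$, with sides parallel to the axes, whose centres $\zeta_Q$ belong to $s\Z^2\cap\{x\geq0\}$. Let $2Q$ be the concentric open square of side $2s$, and let $D_Q$ be the closed disc of radius $\eta$ about $\zeta_Q$.

\medskip\noindent\underline{Step 1: concentrating the expansion.}
Put $\omega_1=dx\wedge dy$. For $t\geq0$ we have $\alpha_t^*\omega_1=(1+\rho_t)\omega_1$, where $\rho_t\geq0$ vanishes if $x\leq0$ or $t=0$. Choose smooth functions $\chi_Q\geq0$, compactly supported in $2Q$, whose sum is one on $\{x\geq0\}$. Choose smooth functions $\beta_Q\geq0$ of integral one supported in $D_Q$, and put $m_Q(t):=\int\chi_Q\rho_t\,\omega_1$.

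The squares $2Q$ form four families of disjoint squares. One family at a time, replace the terms $\chi_Q\rho_t$ of the density $1+\sum\chi_Q\rho_t$ by $m_Q(t)\beta_Q$. The density stays positive, and each change has compact support in $2Q$ and integral zero. By Moser's theorem \cite{Mo} with the parameter $t$, each change is realized by an isotopy supported in $2Q$. Composing the four stages, we obtain an isotopy $g_t$ of the plane, with $g_0=\id$, such that
\begin{equation}\label{eq:concentrated}
(\alpha_t\circ g_t)^*\omega_1=\Big(1+\sum_Qm_Q(t)\beta_Q\Big)\omega_1.
\end{equation}
It moves points by at most $12s$ and fixes $\{x\leq-s\}$.

\medskip\noindent\underline{Step 2: slits and gates.}
Let $\zeta'_Q$ be the midpoint of the right side of $Q$. Define the {\it slit}, the {\it gate} and the {\it box} of $Q$ by
\begin{align*}
S_Q&:=\zeta_Q+[-\tfrac s2+\delta,\tfrac s2-\delta]\times[-4\eta,4\eta],\\
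G_Q&:=\zeta'_Q+[-\delta,\delta]\times[-4\eta,4\eta],\\
O_Q&:=\zeta'_Q+(-4\eta,4\eta)^2.
\end{align*}
In each row of squares, the slits and gates alternate and fill a horizontal strip. We have $D_Q\subset S_Q$, and the boxes are disjoint from each other and from the discs. Consider the open set
\[
\cW:=\{|w|<R\}\setminus\bigcup_Q\Big(\{\zeta\in S_Q\}\cup\{\zeta\in G_Q,\ q\in h\Z\}\Big)\subset\R^{2n}.
\]
For a loop $\gamma$ in $\cW$, let $n_Q(\gamma)$ be the algebraic number of upward passages of its planar projection through $G_Q$. We claim that there is a smooth family of symplectic embeddings $j^Q_\tau:\cW\to\R^{2n}$, $\tau\in\R$, with $j_0^Q$ the inclusion, such that:
\begin{itemize}
\item $j^Q_\tau$ moves only points with $\zeta\in O_Q$, keeps $\zeta$ in $O_Q$, and changes $w$ by at most $h$;
\item for every loop $\gamma$ in $\cW$,
\begin{equation}\label{eq:flux}
\int_{j^Q_\tau\gamma}\lambda=\int_\gamma\lambda+\tau\,n_Q(\gamma).
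\end{equation}
\end{itemize}

To construct it, move the origin of the plane to $\zeta'_Q$. Let $\theta(y)\in[0,1]$ be a smooth function equal to $0$ for $y\leq-\eta/2$ and to $1$ for $y\geq\eta/2$. Take $h$ so small that $hR\max|\theta'|<\eta/4$; this condition does not involve $\delta$. The map
\[
\Lambda(x,y,p,q,\dots):=(x-h\theta'(y)p,\ y,\ p,\ q+h\theta(y),\dots)
\]
is a symplectomorphism. Let $P(\zeta)$ be a smooth radial function equal to $1$ for $|\zeta|\leq\eta$ and to $0$ for $|\zeta|\geq2\eta$. The $1$-form $\vartheta:=-\lfloor q/h\rfloor\,dP$ is smooth and closed on
\[
\cD:=\{|p|<R\}\setminus\{\eta\leq|\zeta|\leq2\eta,\ q\in h\Z\}.
\]
The vector field $X$ defined by $\iota_X\omega=\vartheta$ preserves $w$ and $|\zeta|$, so it has a complete symplectic flow $F_\tau$ on $\cD$. Put $j^Q_\tau:=\Lambda^{-1}F_\tau\Lambda$.

Let us check that $\Lambda(\cW)\subset\cD$. A point with $|p|<R$ whose image under $\Lambda$ satisfies $|\zeta|\leq2\eta$ lies over $O_Q$. The part of $\cW$ over $O_Q$ is given by $|x|<\delta$, $|w|<R$ and $q\notin h\Z$. If such a point has $|y|\leq\eta/2$, its image satisfies $|\zeta|<\eta$. If it has $|y|\geq\eta/2$, its image still satisfies $q\notin h\Z$. So $j_\tau^Q$ is defined on $\cW$, and it has the first property.

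By Cartan's formula, $(j^Q_\tau)^*\lambda-\lambda$ is cohomologous to $\tau\Lambda^*\vartheta$. On $\cW$, the form $\Lambda^*\vartheta$ vanishes except over $O_Q$. There $k:=\lfloor q/h\rfloor$ is locally constant, and $\Lambda^*\vartheta=dA$ for
\[
A:=\begin{cases}-k\,P\circ\Lambda,&y\leq0,\\ 1-(k+1)\,P\circ\Lambda,&y\geq0.\end{cases}
\]
Indeed, for $|y|\leq\eta/2$ we have $P\circ\Lambda=1$ and both expressions equal $-k$, while for $y\geq\eta/2$ the map $\Lambda$ increases $\lfloor q/h\rfloor$ by one. Since $A=0$ for $y\leq-2\eta$ and $A=1$ for $y\geq2\eta$, we get (\ref{eq:flux}).

\medskip\noindent\underline{Step 3: restoring the actions.}
Write $Q\leq Q'$ if $Q'$ equals $Q$ or lies to its right in the same row. The horizontal ray going right from $\zeta_Q$ meets the projection of $\cW$ only in gates. Hence the projection of a loop $\gamma$ in $\cW$ winds $\sum_{Q'\geq Q}n_{Q'}(\gamma)$ times around $D_Q$. Put
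\[
\tau_{Q'}(t):=-\sum_{Q\leq Q'}m_Q(t),
\]
which is a finite sum. Let $j_t:\cW\to\R^{2n}$ be equal to $j^Q_{\tau_Q(t)}$ over each box $O_Q$ and to the inclusion elsewhere, and define
\[
\Phi_t:=\big((\alpha_t\circ g_t)\times\id\big)\circ j_t.
\]
The image of $j_t$ has no points over the discs $D_Q$. So $\Phi_t$ is a symplectic embedding, and $j_t$ does not change winding numbers around the discs. By (\ref{eq:concentrated}), (\ref{eq:flux}) and Stokes' theorem,
\[
\int_{\Phi_t\gamma}\lambda-\int_\gamma\lambda=\sum_{Q'}\tau_{Q'}(t)\,n_{Q'}(\gamma)+\sum_Qm_Q(t)\sum_{Q'\geq Q}n_{Q'}(\gamma)=0.
\]
Thus $\Phi_t$ is generated by a smooth family of functions $H_t$ on $\Phi_t(\cW)$. The isotopy is stationary on the connected set $\Phi_t(\cW)\cap\{x<-s\}=\cW\cap\{x<-s\}$, and we normalize $H_t$ to vanish there. Cutting off $H_t$, we can extend the restriction of $\Phi_t$ to any compact subset of $\cW$ to a Hamiltonian isotopy of $\R^{2n}$, whose Hamiltonian vanishes on $\{x\leq-s\}$.

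\medskip\noindent\underline{Step 4: the exceptional set.}
The slit $S_Q$ lies in the interior of $Q$ and has area less than $8\eta s$. Hence there is a Hamiltonian isotopy of the plane, supported in the interiors of the squares, whose final map $\kappa$ has the property that $\kappa^{-1}(S_Q)$ lies in the round disc of area $9\eta s$ about $\zeta_Q$. Put
\[
E_0:=K\setminus(\kappa\times\id)^{-1}(\cW).
\]
The number of squares that contribute to $E_0$ is bounded in terms of $s$ and $R$. A slit contributes a subset of the product of a disc of area $9\eta s$ with $\{|w|\leq R\}$. A gate contributes a subset of $\kappa^{-1}(G_Q)\times\{|w|\leq R,\ q\in h\Z\}$, and $\kappa^{-1}(G_Q)$ has area $16\delta\eta$. Therefore
\[
\cH(E_0)\leq C(n,s,R)\big(\sqrt\eta+\delta\eta/h\big).
\]
This is less than $\epsilon$ if first $\eta$ and then $\delta$ are small enough. Let $E$ be an open neighbourhood of $E_0$ with $\cH(E)<\epsilon$.

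The set $(\kappa\times\id)(K\setminus E)$ is a compact subset of $\cW$, so we may extend $\Phi_t$ from it as in Step 3. To obtain $\phi_t$, run the isotopy leading to $\kappa\times\id$ during a very short initial time, and then run the extension, slightly reparametrized. The maps $\kappa\times\id$, $j_t$ and $g_t\times\id$ together move points by less than $20s$. The required estimate follows from the uniform continuity of $\alpha_t(\zeta)$ on compact sets, if $s$ was chosen small enough.
\end{proof}

\subsection{A cone of vector fields.}

\begin{defin}
Let $K\subset M$ be compact. A continuous map $\psi:K\to M$ is {\it approximable} if for every $\epsilon>0$ there is a Hamiltonian diffeomorphism $\phi$ of $M$ with
\[
\cH\big(\{z\in K:\dist(\phi(z),\psi(z))\geq\epsilon\}\big)<\epsilon.
\]
For an open set $B\subset M$, let $\cC(B)$ be the set of smooth vector fields on $M$ whose flow $\psi_t$ has the following property. If $K$ is compact and $\psi_t(K)\cap\bar B=\emptyset$ for all $t\in[0,T]$, then $\psi_T|_K$ is approximable.
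\end{defin}

A uniform limit of approximable maps is approximable. If $\psi_1$ is approximable on $K$ and $\psi_2$ is approximable on a compact neighbourhood of $\psi_1(K)$, then $\psi_2\circ\psi_1$ is approximable on $K$. To see this, choose the approximation $\phi_1$ first. Then choose $\phi_2$ with an exceptional set so small that its preimage under $\phi_1$ still has small content.

\begin{lemma}\label{lem:cone}\
\begin{enumerate}
\item[(1)] $\cC(B)$ is a convex cone. It contains the fields supported in $B$, and all smooth fields in its $C^0$-closure.
\item[(2)] The defining property also holds for the isotopy generated by a smooth family $X_t\in\cC(B)$.
\item[(3)] If $\sigma$ is Hamiltonian and $\sigma^{-1}(B')\subset B$, then $\sigma^*\cC(B')\subset\cC(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The flow of $X+Y$ is a limit of alternating compositions of the flows of $X$ and $Y$. The isotopy generated by $X_t$ is a limit of compositions of flows of the fields $X_{t_j}$. If $X_j\to X$ uniformly and $X$ is smooth, the flows converge by Gronwall's inequality. In all three cases entire trajectories converge uniformly. So the approximating trajectories starting in $K$ eventually avoid $\bar B$, and the two observations above apply. The remaining assertions follow directly from the definition.
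\end{proof}

\begin{lemma}\label{lem:finger}
Let $V\subset M$ be a Darboux chart with coordinates $(x,y,w)$, and let $B\subset M$ be open. Suppose that for some $r>0$ the set $N:=\{z\in V:x(z)\geq-r\}\setminus B$ is compact. If $\chi\in C_c^\infty(V)$ equals one near $N$, then $\chi\,b(x)\partial_x\in\cC(B)$.
\end{lemma}

\begin{proof}
Let $K$ and $T$ be as in the definition. The flow fixes $K\setminus N$. The trajectories starting in $K\cap N$ stay in $N$ up to time $T$, so they are trajectories of the model flow. Apply Lemma~\ref{lem:model} to $K\cap N$ with $\epsilon<r$, and multiply the resulting Hamiltonian by $\chi$. The new isotopy is defined on $M$ and fixes $K\setminus N$. For small $\epsilon$, the trajectories starting in $(K\cap N)\setminus E$ stay in the region where $\chi=1$, so the cutoff does not affect them.
\end{proof}

We will also need a smoothing operator. Choose functions $H_1,\dots,H_k$ whose Hamiltonian vector fields span every tangent space of $M$. For $a\in\R^k$, let $\sigma_a$ be the time-one map of $\sum a_jH_j$. The map $(z,a)\mapsto(z,\sigma_a(z))$ is a submersion to $M\times M$ for $a$ near $0$. Let $\varrho$ be a smooth probability density on $\R^k$ supported sufficiently near $0$. Integration along the fibres of the submersion shows that
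\begin{equation}\label{eq:smoothing}
\mathcal S:=\int\sigma_a^*\ \varrho(a)\,da,
\end{equation}
acting on functions or on vector fields, is an integral operator with a smooth kernel.

\begin{prop}\label{pro:divfree}
For every non-empty open set $B\subset M$, the cone $\cC(B)$ contains all divergence free vector fields.
\end{prop}

\begin{proof}
Suppose that $X$ is divergence free and $X\notin\cC(B)$. By Lemma~\ref{lem:cone}(1) and the Hahn--Banach theorem, there is a bounded linear functional $\ell$ on continuous vector fields with $\ell\geq0$ on $\cC(B)$ and $\ell(X)<0$. Fix a ball $B'$ with $\bar B'\subset B$. Take the support of $\varrho$ so small that $\ell(\mathcal SX)<0$ and $\sigma_a^{-1}(B')\subset B$ for $a\in\supp\varrho$. Since $\mathcal S$ has a smooth kernel, $\ell(\mathcal SY)=\int_M\mu(Y)\,\omega^n$ for a smooth $1$-form $\mu$. By Lemma~\ref{lem:cone}(3),
\begin{equation}\label{eq:dual}
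\int_M\mu(Y)\,\omega^n\geq0\quad\text{for all }Y\in\cC(B'),\qquad\int_M\mu(X)\,\omega^n<0.
\end{equation}
In particular, $\mu=0$ on $B'$. We will show that $\mu$ is exact. This contradicts the second inequality, because $X$ preserves $\omega^n$.

Let $\gamma:[0,1]\to M$ be an embedded arc with $\gamma(1)\in B'$. For small $r$, it has a neighbourhood $V$ with Darboux coordinates $(x_0,y,w_0)$ in which
\[
V=\{-2r<x_0<1+r,\ y^2+|w_0|^2<r^2\},\qquad\gamma(t)=(t,0,0),
\]
and $V\cap\{x_0\geq1\}\subset B'$. Identify $\R^{2n-2}$ with $\mathbb C^{n-1}$. For $\tau>0$ put
\[
x:=x_0-\frac{y^2+|w_0|^2}{\tau^2},\qquad w:=\mathrm e^{2\sqrt{-1}\,y/\tau^2}w_0.
\]
Then $(x,y,w)$ are again Darboux coordinates, since the two terms $\mp\tau^{-2}d|w_0|^2\wedge dy$ cancel, and $\partial_x=\partial_{x_0}$. The set $\{x\geq-r\}\setminus B'$ is closed in $V$ and lies in $\{-r\leq x_0\leq1,\ y^2+|w_0|^2\leq\tau^2(1+r)\}$, so it is compact for small $\tau$. By Lemma~\ref{lem:finger}, (\ref{eq:dual}) and the vanishing of $\mu$ on $B'$,
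\[
\int_Vb\Big(x_0-\frac{y^2+|w_0|^2}{\tau^2}\Big)\,\mu(\partial_{x_0})\ dx_0\,dy\,dw_0\geq0.
\]
Divide by $\tau^{2n-1}$ and let $\tau\to0$. We get
\[
\int_0^1\tilde b(t)\,\mu(\dot\gamma(t))\,dt\geq0,\qquad\text{where }\ \tilde b(t):=\int_{\R^{2n-1}}b(t-|u|^2)\,du.
\]
This holds for every parametrization of the arc. So we may replace $\tilde b(t)$ by $\tilde b(g(t))$ for any increasing diffeomorphism $g$ of $[0,1]$. Let $g\to1$ pointwise on $(0,1]$. Since $\tilde b(1)>0$, we obtain $\int_\gamma\mu\geq0$.

As $\dim M\geq3$, every smooth loop based in $B'$ is a $C^1$-limit of such arcs. The same is true of the reversed loop, so all periods of $\mu$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
By Moser's theorem, $\psi$ is the endpoint of a volume preserving isotopy $\psi_t$, $t\in[0,1]$. Fix $z_0\in M$. The curve $t\mapsto\psi_t^{-1}(z_0)$ has zero content, so it has an open neighbourhood $E$ with $\cH(E)<\epsilon/2$. The trajectories starting in the compact set $M\setminus E$ avoid the closure of a small ball $B$ about $z_0$. By Proposition~\ref{pro:divfree} and Lemma~\ref{lem:cone}(2), the map $\psi|_{M\setminus E}$ is approximable, and the theorem follows.
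\end{proof}

\section{Covers by copies of one set.}\label{sec:copies}

Throughout this section $n\geq2$, and $U\subset M$ is a non-empty connected open set. We say that an open set $V\subset M$ is {\it dominated} by $U$ if $v(V)\leq v(U)$ and every map of a finite graph to $V$ is homotopic in $M$ to a map to $U$.

\begin{lemma}\label{lem:squeeze}
Let $V$ be dominated by $U$, and let $K\subset V$ be compact. For every $\epsilon>0$ there is a Hamiltonian diffeomorphism $\phi$ with $\cH(K\setminus\phi^{-1}(U))<\epsilon$.
\end{lemma}

\begin{proof}
We are free to delete from $K$ finitely many open sets of small content. By Theorem~\ref{thm:approx}, it then suffices to map what remains into $U$ by a volume preserving diffeomorphism isotopic to the identity. After deleting a small ball, we may assume that $K$ has strictly smaller volume than $U$.

First we ignore volume. Choose a Morse function $g$ on $M$, with $0$ a regular value and $K\subset\{g\leq0\}\subset V$. Choose a descending Morse--Smale gradient-like field that is standard near the critical points. The points of $\{g\leq0\}$ that flow to critical points of index at least two form a compact set $Z$. It lies in finitely many submanifolds of codimension at least two, so $\cH(Z)=0$, and we delete a neighbourhood of $Z$ from $K$. The unstable manifolds of the critical points of index at most one in $\{g\leq0\}$ form a graph $\Gamma\subset V$. The flow now carries $K$ into any given neighbourhood of $\Gamma$.

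The inclusion of $\Gamma$ is homotopic to a map to $U$. Drag the vertices along the homotopy by an ambient isotopy. Each edge is then homotopic, relative to neighbourhoods of its ends, to a path in $U$. Since $\dim M\geq4$, general position turns these homotopies into an isotopy of the graph. Hence there is a diffeomorphism $\theta_0$, isotopic to the identity, with $K\subset U':=\theta_0^{-1}(U)$.

Now we correct the volume. Since $\int_K\omega^n<\int_{U'}\theta_0^*\omega^n$, there is a volume form $\Omega$ on $M$ that equals $\omega^n$ near $K$, equals $\theta_0^*\omega^n$ outside a compact subset of $U'$, and has the same total integral as $\omega^n$. Moser's theorem on the connected set $U'$ gives $\theta_1$, compactly supported in $U'$, with $(\theta_0\theta_1)^*\omega^n=\Omega$.

The support of $\Omega-\omega^n$ is a compact subset of $M\setminus K$, so it meets finitely many components of this set. Join these components by arcs, and delete thin neighbourhoods of the arcs from $K$. The support now lies in one component of $M\setminus K$. Moser's theorem there gives $\theta_2$, equal to the identity on $K$, with $\theta_2^*\Omega=\omega^n$. The diffeomorphism $\theta_0\theta_1\theta_2$ preserves volume, is isotopic to the identity, and maps $K$ into $U$.
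\end{proof}

Sets of small content are invisible to the Poisson bracket invariant, because they can be cut out in many different positions, each with a small weight. This leads to the following comparison.

\begin{prop}\label{pro:compare}
If $\cV=\{V_i\}_{i\in I}$ is a finite cover of $M$ by open sets dominated by $U$, then $pb_M(U)\leq pb(\cV)$.
\end{prop}

\begin{proof}
Let $\cF=\{f_i\}$ be subordinate to $\cV$, and let $K_i\subset V_i$ be a compact neighbourhood of $\supp f_i$. Fix a density $\varrho$ as in (\ref{eq:smoothing}), such that $\sigma_a(\supp f_i)\subset K_i$ for all $i$ and all $a\in\supp\varrho$. Below, $C$ denotes constants that depend on these choices but not on $\epsilon$.

Given a small $\epsilon>0$, Lemma~\ref{lem:squeeze} provides Hamiltonian diffeomorphisms $\phi_i$ such that the compact set $E:=\bigcup_i\big(K_i\setminus\phi_i^{-1}(U)\big)$ has content less than $\epsilon$. Cover $E$ by balls with $\sum r_j^{2n-1}<\epsilon$. For each ball take a cutoff function $u_j$ that equals one on it, is supported in the doubled ball, and satisfies $|du_j|\leq C/r_j$. Then $u:=1-\prod_j(1-u_j)$ takes values in $[0,1]$, equals one near $E$, and satisfies $\int_M(u+|du|)\,\omega^n\leq C\epsilon$. Since the kernel of $\mathcal S$ is bounded,
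\[
\int\big(u\circ\sigma_a+|d(u\circ\sigma_a)|\big)\,\varrho(a)\,da\leq C\epsilon\qquad\text{at every point of }M.
\]
The Riemann sums of this integral converge uniformly on $M$. So there are finitely many points $a_l\in\supp\varrho$ and weights $\varrho_l\geq0$, with sum one, such that
\[
\sum_l\varrho_l\big(u\circ\sigma_{a_l}+|d(u\circ\sigma_{a_l})|\big)\leq C\epsilon.
\]
It follows that the functions
\[
g_l:=\frac{\varrho_l\,(1-u\circ\sigma_{a_l})}{\sum_{l'}\varrho_{l'}(1-u\circ\sigma_{a_{l'}})}
\]
form a partition of unity with $\sum_l|dg_l|\leq C\epsilon$.

Consider the partition of unity $\cF':=\{f_ig_l\}_{i,l}$. If $z\in\supp(f_ig_l)$, then $\sigma_{a_l}(z)\in K_i\setminus E$, and so $\phi_i\sigma_{a_l}(z)\in U$. Thus $\cF'$ is subordinate to the cover by the sets $(\phi_i\sigma_{a_l})^{-1}(U)$. For coefficients $x_{il}\in[-1,1]$, at any point $z$ we have
\[
d\Big(\sum_{i,l}x_{il}f_ig_l\Big)=\sum_i\Big(\sum_lx_{il}g_l(z)\Big)df_i+\sum_l\Big(\sum_ix_{il}f_i(z)\Big)dg_l.
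\]
All the inner sums belong to $[-1,1]$. So the first term is one of the combinations that appear in the definition of $\nu(\cF)$, and the second has norm at most $C\epsilon$. Hence $pb_M(U)\leq\nu(\cF')\leq\nu(\cF)+C\epsilon$. Let $\epsilon\to0$ and take the infimum over $\cF$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
The fundamental group of a connected graph is free, so the assumptions imply that $V$ is dominated by $U$. So is every Hamiltonian image of $V$. Apply Proposition~\ref{pro:compare}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
(1) For small $r$, cover $M$ by the metric balls of radius $2r$ centred at the points of a maximal $r$-separated set. The degree of this cover is bounded independently of $r$, so it has a subordinate partition of unity with $\sum|df_i|\leq C/r$. Hence its Poisson bracket invariant is at most $C/r^2$. The balls are contractible and have $v\leq Cr^2$. They are therefore dominated by $U$ if $r^2=c\,v(U)$ for a small constant $c=c(M,\omega)>0$. Apply Proposition~\ref{pro:compare}.

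(2) Every cover by Hamiltonian images of $U$ is full, by Proposition~\ref{pro:full}(1). Apply Theorem~\ref{thm:volume}.

(3) The level sets of a Morse function $g$ on $M$ have measure zero. So $g(M)$ can be covered by finitely many open intervals whose preimages have smaller volume than $U$. Since $M$ is simply connected, these preimages are dominated by $U$. They admit a subordinate partition of unity consisting of functions of $g$, which Poisson commute. Proposition~\ref{pro:compare} gives $pb_M(U)=0$.
\end{proof}

\appendix
\section{Bounding Jacobians by Poisson brackets.}\label{app:linear}

We use two facts of convex geometry, see \cite{Sch}. We write $|\cdot|$ for Lebesgue measure. First, for vectors $u_i\in\R^m$, the zonotope $Z=\sum_i[-1,1]u_i$ has volume
\[
|Z|=\frac{2^m}{m!}\sum_{i_1,\dots,i_m}|\det(u_{i_1},\dots,u_{i_m})|.
\]
Second, by the Blaschke--Santal\'o inequality, an origin-symmetric convex body $Z\subset\R^{2n}$ and its polar body satisfy $|Z|\cdot|Z^\circ|\leq(\pi^n/n!)^2$.

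\begin{proof}[Proof of Lemma~\ref{lem:linear}]
Take Darboux coordinates near a point $z$, and let $u_i\in\R^{2n}$ be the Euclidean gradient of $f_i$ at $z$. If the $u_i$ do not span $\R^{2n}$, then $J_\cF$ vanishes at $z$. Otherwise $Z=\sum_i[-1,1]u_i$ is a convex body. Let $J_0$ be the standard complex structure and put $\nu=\nu(\cF)$. By the definition of $\nu$, we have $|\langle J_0u,u'\rangle|\leq\nu$ for all $u,u'\in Z$. This means that $J_0Z\subset\nu Z^\circ$. Therefore
\[
|Z|^2\leq\nu^{2n}|Z|\cdot|Z^\circ|\leq\Big(\frac{(\pi\nu)^n}{n!}\Big)^2.
\]
Lebesgue measure is $|\omega^n|/n!$, so at $z$ we obtain
\[
J_\cF=\frac{(2n)!}{4^n}\,|Z|\,\frac{|\omega^n|}{n!}\leq\binom{2n}n4^{-n}(\pi\nu)^n\,|\omega^n|\leq\frac12(\pi\nu)^n\,|\omega^n|.\qedhere
\]
\end{proof}

\end{document}
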